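\documentclass{amsart}
\usepackage{amssymb,fullpage}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\qbar}{\overline{\mathbb Q}}
\newcommand{\qab}{\mathbb Q^{\mathrm{ab}}}
\newcommand{\qcm}{\mathbb Q^{\mathrm{cm}}}
\newcommand{\hh}{\hat h}
\newcommand{\hns}{h^{\mathrm{ns}}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{dlc}{Dynamical Lang Conjecture}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\title{Points of small height for rational maps with non-split bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

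\begin{abstract}
A conjecture of Silverman predicts that the canonical height of a wandering point for a rational map $f$ over a number field $K$ is at least a constant multiple of the height of $f$. We prove two unconditional results in this direction, with constants that depend neither on $K$ nor on the number of places of bad reduction. (1) The conjectured bound holds if a fixed positive proportion of the height of $f$ comes from places fixed by an automorphism $\sigma$ of $K$, unless $f$ and $f^\sigma$ are intertwined. (2) It holds if $K$ is a CM field and $f$ has potentially good reduction at the primes that split over the real subfield, unless $f$ descends to that subfield. In both cases the number of $K$-rational preperiodic points is uniformly bounded as well. As applications we obtain new cases of Lang's conjecture for elliptic curves, and an absolute bound for the number of abelian preperiodic points of $z^2+c$ when $c$ is a non-real cyclotomic integer.
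\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}\label{background}
Let $K$ be a number field and let $f\in K(z)$ have degree $d\ge2$. The \emph{canonical height} of a point $x\in\PP^1(\qbar)$ is $\hh_f(x)=\lim d^{-n}h(f^n(x))$, where $h$ is the absolute logarithmic Weil height. It vanishes exactly at the preperiodic points of $f$; all other points are called \emph{wandering}. We are concerned with how small $\hh_f(x)$ can be, for wandering $x\in\PP^1(K)$, compared with the height of $f$.

To define the latter, let $|\cdot|_v$ be the absolute value at a place $v$ of $K$ that extends a standard absolute value on $\Q$, and let $\C_v$ be a completed algebraic closure of $K_v$. Put $n_v=[K_v:\Q_v]/[K:\Q]$. Put $e_v=1$ if $v$ is archimedean and $e_v=0$ otherwise. Lift $f$ to a pair $F$ of binary forms of degree $d$, let $\|F\|_v$ be the largest absolute value of a coefficient, and set
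\[
\lambda_v(f)=\log\|F\|_v-\frac1{2d}\log|\Res F|_v+de_v,\qquad
m_v(f)=\inf_{\varphi\in\PGL_2(\C_v)}\lambda_v(\varphi^{-1}f\varphi).
\]
Hadamard's inequality gives $m_v(f)\ge e_v$, and $m_v(f)=0$ at a finite place of potentially good reduction. We use two global heights:
\[
H(f)=\sum_v n_vm_v(f),\qquad H_K(f)=d+\min_{\varphi\in\PGL_2(K)}h(\varphi^{-1}f\varphi).
\]
Here the Weil height of a map is that of its vector of coefficients. The product formula gives $1\le H(f)\le H_K(f)$. A regular function on the moduli space of degree $d$ maps is a form in the coefficients of $F$ divided by a power of $\Res F$. Hence any Weil height on that space is $O(H(f))$. The following is a version of \cite[Conj.~4.98]{silverman}.

\begin{dlc}[Silverman]
Given $K$ and $d\ge2$, there is $\delta>0$ such that $\hh_f(x)\ge\delta H(f)$ for every $f\in K(z)$ of degree $d$ and every wandering point $x\in\PP^1(K)$.
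\end{dlc}

Silverman's statement also involves the minimal resultant of $f$, whose normalized logarithmic norm is at most $2dH_K(f)$. The conjecture is modeled on one of Lang for elliptic curves, which Hindry and Silverman \cite{hindry-silverman} proved for curves of bounded Szpiro ratio. Its companion is the conjecture of Morton and Silverman \cite{morton-silverman} that the number of $K$-rational preperiodic points is bounded in terms of $d$ and $[K:\Q]$.

The general unconditional results on these problems have constants that deteriorate with the number of places of bad reduction, the archimedean places included. This is so in the work of Benedetto \cite{benedetto}, Ingram \cite{ingram} and Looper \cite{looper-lower} on polynomials, and of Baker \cite{baker} and Yap \cite{yap} on rational maps. Looper \cite{looper-abcd} removed this dependence for polynomials by assuming a generalization of the $abc$ conjecture. Recently R.~Zhang \cite{rzhang} proved uniform boundedness of preperiodic points for $z^d+c$ when $d\ge4$, with a bound that depends on $K$, and Looper and Yap \cite{looper-yap} obtained uniform bounds for small points on abelian varieties over function fields.

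A second line of work fixes the map and enlarges the field. Dvornicich and Zannier \cite{dvornicich-zannier} showed that a non-exceptional polynomial has finitely many preperiodic points in the cyclotomic closure of $K$. Ferraguti and Pagano \cite{ferraguti-pagano} proved finiteness and a height gap over $K^{\mathrm{ab}}$ for non-exceptional rational maps. Sano \cite{sano} determined the postcritically finite maps $z^d+c$ with $c$ in a CM field. These results lead us to two questions:
\begin{enumerate}
\item For which maps can the conjecture be proved with no restriction on the number of bad places?
\item Over the union of all CM fields, which maps with everywhere potentially good reduction satisfy bounds depending only on $d$?
\end{enumerate}

\subsection{Outline of the paper}
Our approach is to compare a point with one of its Galois conjugates. We say that an automorphism $\sigma$ of $K$ \emph{fixes} a place $v$ if $|\sigma\alpha|_v=|\alpha|_v$ for all $\alpha\in K$. At such a place, two points $(x,\sigma x)$ of $\PP^1\times\PP^1$ that are close in one coordinate are equally close in the other. This makes an interpolation determinant unusually small at $v$. If these places carry enough of the height of $f$, the product formula forces the determinant to vanish.

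In \S\ref{tools} we prove the estimates that hold at every place. They follow the method of Baker \cite{baker}. The plan of setting such estimates against a gain at selected places is that of \cite{hindry-silverman} and, in higher dimension, of \cite{looper-yap}. In \S\ref{fixed} we establish the gain at fixed places, by an expansion in the style of Bombieri and Pila \cite{bombieri-pila}, and prove Theorem \ref{main}. In \S\ref{cm} we treat CM fields by a different argument, and \S\ref{examples} contains the applications. Comparison with a conjugate is a classical device in the theory of heights; see Schinzel \cite{schinzel} and Amoroso and Dvornicich \cite{amoroso-dvornicich}, and in dynamics \cite{ferraguti-pagano}.

\subsection{Main results}
Call an irreducible curve in $\PP^1\times\PP^1$ over $\qbar$ \emph{non-fibral} if it dominates both factors. As in \cite{favre-gauthier}, two maps $f,f'$ of degree $d$ are \emph{intertwined} if some non-fibral curve is periodic under $(f,f')$. We write $f^\sigma$ for the map obtained by applying $\sigma$ to the coefficients of $f$.

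\begin{thm}\label{main}
Let $d\ge2$ and $\eps>0$. There are constants $B$ and $\delta>0$, depending only on $d$ and $\eps$, with the following property. Let $\sigma$ be an automorphism of a number field $K$, and let $f\in K(z)$ be a map of degree $d$ such that
\begin{equation}\label{weight}
\sum_{v\text{ fixed by }\sigma}n_vm_v(f)\ge\eps H(f).
\end{equation}
If $f$ and $f^\sigma$ are not intertwined, then at most $B$ points $x\in\PP^1(K)$ satisfy $\hh_f(x)\le\delta H(f)$.
\end{thm}

In particular, such a map has at most $B$ preperiodic points in $\PP^1(K)$. Applying the theorem to $x,f(x),\dots,f^B(x)$ shows that every wandering point $x\in\PP^1(K)$ satisfies $\hh_f(x)>\delta d^{-B}H(f)$. Each of our counting statements yields a height bound in this way.

For an algebraic number $\alpha$, let $\hns(\alpha)$ be the sum of $n_v\log^+|\alpha|_v$ over the places $v$ of $\Q(\alpha)$ that have local degree greater than $1$. We write $f_c(z)=z^2+c$.

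\begin{cor}\label{bounded_degree}
Given $D\ge1$ and $\eps>0$, there are $B$ and $\delta>0$ such that the following hold over every number field $K$ of degree at most $D$.
\begin{enumerate}
\item If $c\in K$ and $\hns(c)\ge\eps h(c)$, then at most $B$ points $x\in K$ satisfy $\hh_{f_c}(x)\le\delta\max\{1,h(c)\}$.
\item Let $E/K$ be an elliptic curve whose $j$-invariant satisfies $\hns(j)\ge\eps h(j)$. Assume that $E$ is not isogenous over $\qbar$ to a curve whose $j$-invariant is a conjugate of $j$ other than $j$ itself. Then every non-torsion point $P\in E(K)$ has N\'eron--Tate height at least $\delta\max\{1,h(j)\}$.
\end{enumerate}
\end{cor}

For semistable curves, part (2) gives Lang's inequality, with no hypothesis on the Szpiro ratio. Part (1) applies, for instance, to every non-real $c\in\Q(i)$ whose denominator is a product of any number of primes congruent to $3$ modulo $4$. Since the constants in Theorem \ref{main} do not involve $[K:\Q]$, we can also treat infinite extensions.

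\begin{cor}\label{abelian}
Given $s\ge0$, there are $B$ and $\delta>0$ with the following property. Let $c\in\qab$ be non-real and integral outside a set of $s$ rational primes, none of which splits completely in $\Q(c)$. Then at most $B$ points $x\in\qab$ satisfy $\hh_{f_c}(x)\le\delta\max\{1,h(c)\}$.
\end{cor}

When $\sigma$ is complex conjugation on a CM field and fixes every bad place, we can identify the exceptional maps and use the larger height $H_K$.

\begin{thm}\label{main_cm}
Let $d\ge2$. There are constants $B$ and $\delta>0$, depending only on $d$, with the following property. Let $K$ be a CM field with maximal totally real subfield $K^+$. Let $f\in K(z)$ have degree $d$ and potentially good reduction at every prime of $K$ that is split over $K^+$. If $f$ is not conjugate over $K$ to an element of $K^+(z)$, then at most $B$ points $x\in\PP^1(K)$ satisfy $\hh_f(x)\le\delta H_K(f)$.
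\end{thm}

This answers question (2). Let $\qcm\supset\qab$ be the union of all CM fields. Any finite subset of $\qcm$ lies in a single CM field, so the theorem has the following consequence.

\begin{cor}\label{all_cm}
Let $f\in\qcm(z)$ have degree $d\ge2$ and everywhere potentially good reduction. Then either $f$ is conjugate over $\qcm$ to a map with totally real coefficients, or at most $B$ points of $\PP^1(\qcm)$ satisfy $\hh_f(x)\le\delta H(f)$. Here $B$ and $\delta>0$ depend only on $d$.
\end{cor}

\begin{rem}
The exceptions in Theorems \ref{main} and \ref{main_cm} cannot be dropped. The map $z^2-3$ has everywhere good reduction, and its filled Julia set is real. It therefore has infinitely many totally real preperiodic points.
\end{rem}

\subsection{Future work}
We do not prove the Dynamical Lang Conjecture in general. Our method gains nothing at places of local degree one, and in particular it says nothing about maps defined over $\Q$. We have also not computed the constants, and the proof of Proposition \ref{arch_gain} uses a compactness argument. It would be interesting to make Theorem \ref{main} effective and to extend it to abelian varieties.

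\section{Green's functions and determinants}\label{tools}
From now on $C$ denotes a positive constant depending only on $d$, and $C_M$ one depending only on $d$ and an integer $M$. Both may change from one occurrence to the next. We write $X\in\C_v^2\setminus\{0\}$ for a lift of $x\in\PP^1(\C_v)$, and $\|X\|$ for its maximum norm. We put $X\wedge Y=X_1Y_2-X_2Y_1$.

\subsection{Green's functions}
We recall some standard facts; see \cite[Ch.~10]{baker-rumely}. Fix a place $v$ and a map $f\in\C_v(z)$ of degree $d$. Scale the lift $F$ so that $|\Res F|=1$. Each $\Res(F)X_i^{2d-1}$ is a combination of the components of $F$, with coefficients that are universal integer polynomials. Together with the triangle inequality, this gives
\[\bigl|\log\|F(X)\|-d\log\|X\|\bigr|\le C\lambda_v(f).\]
Hence the limit $G_v(X)=\lim d^{-n}\log\|F^n(X)\|$ exists and satisfies
\begin{equation}\label{G}
G_v(F(X))=dG_v(X),\qquad \bigl|G_v(X)-\log\|X\|\bigr|\le C\lambda_v(f).
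\end{equation}
For distinct points $x,y$ define
\[g_v(x,y)=-\log|X\wedge Y|+G_v(X)+G_v(Y).\]
Conjugating $F$ by $A\in\SL_2(\C_v)$ preserves the resultant and replaces $G_v$ by $G_v\circ A$. So $g_v$ does not depend on the coordinate on $\PP^1$. If $v$ is finite and $f$ has potentially good reduction, then $G_v(X)=\log\|X\|$ in a suitable coordinate, and therefore $g_v\ge0$.

If $f$ has a lift $F_0$ over $K$, then $G_v$ is the escape rate of $F_0$ minus $\log|\Res F_0|_v/(2d(d-1))$. For $K$-rational points and lifts, the product formula thus gives
\begin{equation}\label{global}
\sum_vn_vG_v(X)=\hh_f(x),\qquad \sum_vn_vg_v(x,y)=\hh_f(x)+\hh_f(y).
\end{equation}

\subsection{Lower bounds at all places}
The letter $M$ will always denote an integer of the form $d^{2k}$ with $k\ge1$, and $N=M^2$.

\begin{lem}\label{basis}
The binary forms of degree $M-1$ over $\C_v$ have a basis $b_1,\dots,b_M$ whose determinant with respect to the monomials has absolute value $1$, and which satisfies
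\[\log|b_i(X)|\le(M-1)G_v(X)+C\sqrt M\,\lambda_v(f).\]
\end{lem}

\begin{proof}
Put $q=d^k$ and $F^k=(P,Q)$. We take the forms
\[X_1^aX_2^{q-1-a}P^bQ^{q-1-b},\qquad 0\le a,b<q.\]
The inequality follows from \eqref{G}.

Now let $P,Q$ be any coprime forms of degree $q$ over any field $\Bbbk$. Then $\Bbbk[X_1,X_2]$ is a free graded $\Bbbk[P,Q]$-module with generators in degrees at most $2q-2$. The generators of degree congruent to $-1$ modulo $q$ are the monomials of degree $q-1$. So the displayed forms are a basis in degree $q^2-1$. Their determinant, viewed as an integer polynomial in the coefficients of $P$ and $Q$, is therefore a unit once $\Res(P,Q)$ is inverted. As the resultant is irreducible, the determinant is a power of it up to sign. Finally, $\Res(F^k)$ is a power of $\Res F$ up to sign.
\end{proof}

Let $f'$ be a second map of degree $d$, with escape rate $G'_v$. By a \emph{configuration} we mean $N$ points $(x_i,y_i)$ of $\PP^1\times\PP^1$. Let $\Delta$ be the determinant obtained by evaluating the $N$ monomials of bidegree $(M-1,M-1)$ at lifts $(X_i,Y_i)$. Define
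\[
\Gamma_v=\frac1N\sum_{i=1}^N\bigl(G_v(X_i)+G'_v(Y_i)\bigr)-\frac{\log|\Delta|}{N(M-1)}\in(-\infty,\infty].
\]
This does not depend on the lifts. It does not depend on the coordinates on the two factors either, because $\SL_2\times\SL_2$ acts with determinant $1$ on the space of forms.

\begin{lem}\label{lower}
There is a constant $C_0$, depending only on $d$, such that the following hold.
\begin{enumerate}
\item For $n\ge2$ distinct points of $\PP^1(\C_v)$, the average of $g_v$ over pairs of them is at least $-C_0m_v(f)/\sqrt n$.
\item Every configuration satisfies $\Gamma_v\ge-C_0\bigl(m_v(f)+m_v(f')\bigr)/\sqrt M$.
\end{enumerate}
\end{lem}

\begin{proof}
By coordinate invariance it suffices to prove both bounds with $\lambda_v$ in place of $m_v$. For $M$ points we have $\prod_{i<j}|X_i\wedge X_j|=|\det(b_i(X_j))|$. Expanding the determinant gives
\[\sum_{i<j}g_v(x_i,x_j)\ge-CM^{3/2}\lambda_v(f)-e_v\log M!.\]
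Since $e_v\le\lambda_v(f)$, this proves (1) for $n=M$. For general $n\ge d^2$, choose $M$ with $M\le n<d^2M$ and average over subsets of size $M$. For $n<d^2$, use \eqref{G} directly.

For (2), compute $\Delta$ in the basis $b_i(X)b'_j(Y)$, where the $b_j'$ are the forms attached to $f'$. Then expand in the same way.
\end{proof}

Part (1) is a weak form of the main result of \cite{baker}.

\subsection{Interpolation}
In a given coordinate on $\PP^1$, put
\[u(x)=G_v(X)-\log\|X\|,\qquad \ell(x,y)=\log\frac{2^{e_v}\|X\|\,\|Y\|}{|X\wedge Y|}\ge0.\]
Thus $g_v(x,y)=\ell(x,y)+u(x)+u(y)-e_v\log2$.

\begin{lem}\label{interpolation}
Let $f$ have degree $d$.
\begin{enumerate}
\item For distinct points $x_0,\dots,x_d\in\PP^1(\C_v)$,
\[\lambda_v(f)\le\max_i\bigl(du(x_i)-u(f(x_i))\bigr)+\sum_{i<j}\ell(x_i,x_j)+Ce_v.\]
\item For distinct points $x_0,\dots,x_{2d}\in\PP^1(\qbar)$ and $f\in\qbar(z)$,
\[h(f)\le C+C\max_i\max\{h(x_i),h(f(x_i))\}.\]
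\end{enumerate}
\end{lem}

\begin{proof}
Choose lifts of norm $1$. By \eqref{G} we have $\log\|F(X_i)\|=du(x_i)-u(f(x_i))$. Part (1) now follows from Lagrange's formula
\[F(X)=\sum_iF(X_i)\prod_{j\ne i}\frac{X\wedge X_j}{X_i\wedge X_j}.\]

For (2), let $Y_i$ be a lift of $f(x_i)$. Consider the linear equations $\tilde F(X_i)\wedge Y_i=0$ in the coefficients of a pair $\tilde F$ of forms of degree $d$. For any solution, the form $\tilde F\wedge F$ has degree $2d$ and $2d+1$ zeros, so $\tilde F$ is a multiple of $F$. Now apply Cramer's rule.
\end{proof}

\section{Places fixed by an automorphism}\label{fixed}
In this section $\sigma\ne1$ is an automorphism of $K$ and $f'=f^\sigma$. We consider configurations $(x_i,\sigma x_i)$ with distinct $x_i\in\PP^1(K)$. Such a configuration is called \emph{paired} if $x_{2i}=f(x_{2i-1})$ for all $i\le N/2$. Our aim is to improve Lemma \ref{lower}(2) to a positive lower bound at the places fixed by $\sigma$.

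\subsection{Clusters of points}

\begin{lem}\label{cluster}
Let $M$ be sufficiently large and put $\beta=5/(2M)$. Let $(\xi_i,\eta_i)$ be $m\le N/2$ points of $\C_v^2$ such that
\[|\xi_i|,|\eta_i|\le2^{e_v},\qquad |\xi_i-\xi_j|=|\eta_i-\eta_j|\ne0\quad(i\ne j).\]
Then every $m\times m$ minor of the matrix $(\xi_i^a\eta_i^b)$, with columns indexed by $0\le a,b<M$, has absolute value at most
\[C_M^{e_v}\prod_{i<j}|\xi_i-\xi_j|^\beta.\]
\end{lem}

\begin{proof}
Let $\phi(m)$ be the least value of $\sum(a+b)$ over $m$ distinct pairs of non-negative integers. We claim that
\begin{equation}\label{phi}
\phi(m)\ge\beta m(m-1)/2.
\end{equation}
List the pairs by increasing sum, starting with index $0$. The pair of index $j$ has sum at least $\sqrt{2j}-3/2$, so
\[\phi(m)\ge\tfrac{2\sqrt2}3(m-1)^{3/2}-\tfrac32m.\]
Since $M\ge\sqrt{2m}$, the right side of \eqref{phi} is at most $\frac5{4\sqrt2}m^{3/2}$. As $\frac{2\sqrt2}3>\frac5{4\sqrt2}$, the claim holds when $m$ exceeds an absolute constant. For the remaining $m$ it follows from $\phi(m)\ge m-1$, once $M$ is large.

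We now use induction on $m$, the case $m=1$ being clear. Let $r=|\xi_q-\xi_p|\le4^{e_v}$ be the largest of the distances, and write
\[\xi_i=\xi_p+(\xi_q-\xi_p)\xi_i',\qquad \eta_i=\eta_p+(\eta_q-\eta_p)\eta_i'.\]
The points $(\xi_i',\eta_i')$ again satisfy the hypotheses. Expand each monomial about $(\xi_p,\eta_p)$ and apply the Cauchy--Binet formula. By \eqref{phi}, each original minor is at most $C_M^{e_v}r^{\beta m(m-1)/2}$ times the largest minor for the new points. It therefore suffices to treat the new points.

Divide them into two groups: those for which $\xi_i'$ can be reached from $\xi_p'=0$ by steps of length less than $m^{-e_v}$ between the $\xi_j'$, and the rest. The second group contains $\xi_q'=1$, and distances between the groups are at least $m^{-e_v}$. Laplace expansion along the two groups and the induction hypothesis finish the proof.
\end{proof}

\subsection{The gain at a fixed place}

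\begin{prop}\label{gain}
There are $\kappa>0$ and $M_0$, depending only on $d$, such that the following holds. If $M\ge M_0$ and $\sigma$ fixes $v$, then every paired configuration satisfies
\[\Gamma_v\ge\kappa\,m_v(f)-C_Me_v.\]
\end{prop}

\begin{proof}
\textbf{Step 1: Choice of coordinate.} We may change coordinates by any $\varphi\in\PGL_2(K)$ on the first factor and by $\varphi^\sigma$ on the second. First make all the $x_i$ finite. Among the closed discs that are centered at some $x_i$ and contain more than $N/2$ of the points, choose one of least radius. Its radius is of the form $|x_i-x_j|$, so an affine map over $K$ takes it to the unit disc. After this normalization, fewer than $N/2$ of the points have $|x_i|>1$, and a closed disc of radius less than $1$ centered at some $x_i$ contains at most $N/2$ of them.

We partition the points into classes. If $v$ is finite, we use the residue classes of $\PP^1$. If $v$ is archimedean, we use the components of the graph that joins points at spherical distance less than $\tau/N$, where $\tau>0$ is a small absolute constant. Each class is then of one of two kinds. Either it lies in $\{|x|>1\}$, or it lies in a closed disc of radius less than $1$ about a point $x_i$ with $|x_i|\le1$. In particular each class has at most $N/2$ elements. Points in different classes satisfy $\ell(x_i,x_j)\le C_Me_v$.

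\textbf{Step 2: The determinant.} Take $X_i=(1,1/x_i)$ in classes of the first kind and $X_i=(x_i,1)$ in the others. Put $Y_i=\sigma X_i$. Since $\sigma$ fixes $v$, we have $G_v'(Y_i)=G_v(X_i)\ge u(x_i)$. For the same reason Lemma \ref{cluster} applies to each class, with $\xi_i=1/x_i$ or $\xi_i=x_i$, and $\eta_i=\sigma\xi_i$. Laplace expansion along the classes gives
\[-\log|\Delta|\ge\beta\sum_{i<j}\ell(x_i,x_j)-C_Me_v.\]
For a set $I$ of indices, let $U_I$ be the average of $u(x_i)$ over $I$, and let $L_I$ be the average of $\ell(x_i,x_j)$ over pairs in $I$. We omit the subscript when $I$ contains all indices. Since
\[\frac{\beta(N-1)}{2(M-1)}=\frac{5(M+1)}{4M}\ge\frac54,\]
we obtain
\begin{equation}\label{Q}
\Gamma_v\ge Q-C_Me_v,\qquad\text{where } Q=2U+\tfrac54L.
\end{equation}

\textbf{Step 3: The size of $f$.} By Lemma \ref{lower}(1),
\[2U_I+L_I\ge-s\quad\text{whenever }\#I\ge N/8,\qquad\text{where } s=3C_0m_v(f)/M.\]
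Put $w=Q+2s$. Taking $I$ to be the full set gives $w\ge L/4+s$. Hence
\[0\le s\le w,\qquad L\le4w,\qquad 2U\le w.\]

Now let $I$ consist of the $\lceil N/8\rceil$ indices at which $u(x_i)$ is smallest. As $\ell\ge0$, we have $L_I\le100L$ for large $M$, and so $U_I\ge-201w$. It follows that the numbers $u(x_i)+201w$ with $i\notin I$ are non-negative, and that their sum is at most $202Nw$. At most $N/8$ of them can exceed $1616w$. Thus $|u(x_i)|\le1616w$ for all but at most $N/4+1$ indices.

Because the configuration is paired, for large $M$ there are at least $N/5$ points $x$ among the $x_i$ with both $|u(x)|\le1616w$ and $|u(f(x))|\le1616w$. The average of $\ell$ over pairs of these points is at most $CL$. So we can choose $d+1$ of them for which the sum of $\ell$ over all pairs is at most $Cw$. Lemma \ref{interpolation}(1) now yields
\[m_v(f)\le\lambda_v(f)\le Cw+Ce_v\le CQ+Cm_v(f)/M+Ce_v.\]
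For large $M$ this gives $Q\ge\kappa m_v(f)-Ce_v$, and the result follows from \eqref{Q}.
\end{proof}

\subsection{Archimedean places of bounded size}
Proposition \ref{gain} says nothing at an archimedean place where $m_v(f)$ is small. For such places we use the equidistribution of Fekete points \cite[Thm.~C and the discussion following it]{bbw}.

\begin{thm}[Berman--Boucksom--Witt Nystr\"om]\label{fekete}
Let $\mathcal L$ be an ample line bundle on a complex projective manifold, with a continuous plurisubharmonic metric. For each $k$ let $P_k$ be a tuple of $N_k=h^0(\mathcal L^k)$ points. Evaluate a basis of $H^0(\mathcal L^k)$ at $P_k$, and suppose that the norm of the resulting determinant is within a factor $e^{o(kN_k)}$ of its maximum over all tuples. Then the $P_k$ equidistribute to the normalized Monge--Amp\`ere measure of the metric.
\end{thm}

The theorem also applies along a subsequence of degrees, since the missing terms can be filled in with maximizing tuples.

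\begin{prop}\label{arch_gain}
For every $R>0$ there are $\kappa_R>0$ and $M_R$, depending only on $d$ and $R$, such that the following holds. If $v$ is an archimedean place fixed by $\sigma$ with $m_v(f)\le R$, and $M\ge M_R$, then every configuration $(x_i,\sigma x_i)$ satisfies $\Gamma_v\ge\kappa_R$.
\end{prop}

\begin{proof}
Embed $K$ in $\C$ by means of $v$. Since $\sigma\ne1$ fixes $v$, it acts as complex conjugation. So $f'=\bar f$, and the configuration lies in the closed set $\mathcal A=\{(x,\bar x):x\in\PP^1(\C)\}$.

If the proposition fails, there are complex maps $f_j$ with $m_v(f_j)\le R$, integers $M_j\to\infty$, and configurations in $\mathcal A$ with $\limsup\Gamma_v\le0$. Changing coordinates by a pair $(\varphi,\bar\varphi)$ preserves $\mathcal A$, so we may assume that $\lambda_v(f_j)\le R+1$. The normalized lifts are then bounded, and a subsequence converges to a lift $F$ with $|\Res F|=1$. Let $f$ be the corresponding map. The escape rates converge uniformly, because by \eqref{G} the limits defining them converge uniformly in $j$. Hence we still have $\limsup\Gamma_v\le0$ when $\Gamma_v$ is computed for $(f,\bar f)$.

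On the other hand, Lemma \ref{lower}(2) gives $\Gamma_v\ge-o(1)$ for all configurations in $\PP^1\times\PP^1$. So Theorem \ref{fekete} applies to $\mathcal O(1,1)$ with the metric defined by the escape rates of $F$ and $\bar F$. Our configurations therefore equidistribute to $\mu_f\times\mu_{\bar f}$, the product of the measures of maximal entropy. These measures have no atoms, so their product gives $\mathcal A$ measure zero. This is impossible, as $\mathcal A$ is closed and contains every configuration in the sequence.
\end{proof}

\subsection{The global argument}
Write $H=H(f)=H(f^\sigma)$ and $\Phi=(f,f^\sigma)$.

\begin{thm}\label{curve}
There are $B_1$ and $\delta_1>0$, depending only on $d$ and $\eps$, such that if \eqref{weight} holds, then the set
\[S=\{(x,\sigma x):x\in\PP^1(K),\ \hh_f(x)\le\delta_1H\}\]
lies on a curve of bidegree $(B_1,B_1)$.
\end{thm}

\begin{proof}
We have $\hh_{f^\sigma}(\sigma x)=\hh_f(x)$. So \eqref{global} and the product formula show that a configuration with $\Delta\ne0$ satisfies
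\begin{equation}\label{sum}
\sum_vn_v\Gamma_v=\frac2N\sum_{i=1}^N\hh_f(x_i).
\end{equation}
Let $\theta$ be the sum of $n_v$ over the archimedean places fixed by $\sigma$. Choose $M_1\ge M_0$ with $2C_0/\sqrt{M_1}\le\kappa\eps/4$. Put $\theta_0=\kappa\eps/(4C_{M_1})$, where $C_{M_1}$ is the constant of Proposition \ref{gain}.

\textbf{Case 1:} $\theta\le\theta_0H$. Take $M=M_1$. Apply Proposition \ref{gain} at the fixed places and Lemma \ref{lower}(2) at the others. For a paired configuration we get
\[\sum_vn_v\Gamma_v\ge\kappa\eps H-C_{M_1}\theta-2C_0H/\sqrt{M_1}\ge\kappa\eps H/2.\]

\textbf{Case 2:} $\theta>\theta_0H$. Put $R=2/\theta_0$. The sum of $n_v$ over the places with $m_v(f)>R$ is at most $\theta_0H/2$. So the sum of $n_v$ over the fixed archimedean places with $m_v(f)\le R$ is at least $\theta_0H/2$. Choose $M_2\ge M_R$ with $2C_0/\sqrt{M_2}\le\kappa_R\theta_0/4$, and take $M=M_2$. Apply Proposition \ref{arch_gain} at these places and Lemma \ref{lower}(2) at the others. We get $\sum_vn_v\Gamma_v\ge\kappa_R\theta_0H/4$.

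In either case the left side of \eqref{sum} is at least $\eta H$ for paired configurations, where $\eta>0$ depends only on $d$ and $\eps$. Put $\delta_1=\eta/(3d)$ and $B_1=(d+1)\max\{M_1,M_2\}$. By \eqref{sum}, every paired configuration drawn from $S\cup\Phi(S)$ has $\Delta=0$.

Suppose that $S$ lies on no curve of bidegree $(B_1,B_1)$. We construct a paired configuration with $\Delta\ne0$, two points at a time. Let $V$ be the space of forms of bidegree $(M-1,M-1)$ that vanish at the points already chosen. If $\dim V\ge2$, take independent $s,t\in V$. The form
\[s\cdot(t\circ\Phi)-t\cdot(s\circ\Phi)\]
is nonzero, because composing the nonconstant function $s/t$ with $\Phi$ multiplies the bidegree of its polar divisor by $d$. So this form is nonzero at some $P\in S$. Adding $P$ and $\Phi(P)$ lowers $\dim V$ by $2$. If at the end $\dim V=1$, we add a point of $S$ at which $V$ does not vanish. The $N$ chosen points impose independent conditions. Hence they are distinct and $\Delta\ne0$, a contradiction.
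\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A map is intertwined with itself, so $\sigma\ne1$. Let $Z$ be the curve of Theorem \ref{curve}. It has at most $2B_1$ irreducible components over $\qbar$. Put $\delta=\delta_1d^{-2B_1}$ and $B=4d^{2B_1}B_1^3$.

Suppose that more than $B$ points satisfy $\hh_f(x)\le\delta H$. Then some component $Z_0$ contains more than $2d^{2B_1}B_1^2$ of the corresponding points $(x,\sigma x)$. It is non-fibral, since $x$ and $\sigma x$ determine each other. For $0\le k\le2B_1$, all these points lie on $\Phi^{-k}(Z)$, which has bidegree $(d^kB_1,d^kB_1)$. By B\'ezout's theorem $Z_0\subset\Phi^{-k}(Z)$, so $\Phi^k(Z_0)$ is a component of $Z$. Two of these $2B_1+1$ curves must coincide. This gives a periodic non-fibral curve, contrary to hypothesis.
\end{proof}

\section{Maps over CM fields}\label{cm}
Let $K$ be a CM field, with complex conjugation $\alpha\mapsto\bar\alpha$. Assume that $f$ has potentially good reduction at every place in the set $\mathcal S$ of primes that are split over $K^+$. Every place outside $\mathcal S$ is fixed by conjugation. Throughout this section $H=H_K(f)$.

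A \emph{circle} is an image of $\PP^1(K^+)$ under $\PGL_2(K)$. Three distinct points of $\PP^1(K)$ lie on a unique circle, and four lie on a circle if and only if their cross-ratio is in $K^+$. We will show that almost all points of small height lie on one circle. To do so we study the quotients
\[\rho(\chi)=\chi/\bar\chi\]
for cross-ratios $\chi$. When $\chi$ is a unit, $\rho(\chi)$ is a root of unity, a fact long used for unit equations in CM fields; see Gy\H{o}ry \cite{gyory}, and also \cite{sano}. In our setting $\rho(\chi)$ will only have small height.

\subsection{Cross-ratios}
For distinct $x,y\in\PP^1(K)$ put
\[\gamma(x,y)=\sum_{v\in\mathcal S}n_vg_v(x,y).\]
Every term of this sum is non-negative.

\begin{lem}\label{gamma}\mbox{}
\begin{enumerate}
\item For $n\ge2$ distinct points with $\hh_f\le tH$, the average of $\gamma$ over pairs is at most $(2t+C_0/\sqrt n)H$.
\item Let $\chi$ be a cross-ratio of four distinct points, and suppose that $\gamma\le t$ on each pair of them. Then $h(\rho(\chi))\le4t$. If $\chi\notin K^+$, then also $h(\chi)\le8t+\log2$.
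\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{global} and Lemma \ref{lower}(1), applied at the places outside $\mathcal S$.

For (2), note that $\log|\chi|_v$ is a signed sum of four values of $g_v$. Since $|\rho(\chi)|_v=1$ outside $\mathcal S$, and $\mathcal S$ is stable under conjugation,
\[h(\rho(\chi))=\frac12\sum_{v\in\mathcal S}n_v\bigl|\log|\rho(\chi)|_v\bigr|\le\sum_{v\in\mathcal S}n_v\bigl|\log|\chi|_v\bigr|\le4t.\]
The same bound holds for $1-\chi$, which is another cross-ratio of the same points. Put $\rho=\rho(\chi)$ and $\rho'=\rho(1-\chi)$. If $\chi\notin K^+$, then $\rho\ne\rho'$ and
\[\chi=\frac{\rho\rho'-\rho}{\rho'-\rho}.\]
Hence $h(\chi)\le h(\rho)+h(\rho')+\log2$.
\end{proof}

We need the following consequence of a theorem of S.~Zhang \cite{szhang}; see also \cite[Thm.~4.2.2]{bombieri-gubler}.

\begin{thm}[Zhang]\label{zhang}
Let $W$ be a proper closed subvariety of $\mathbb G_m^r$ over $\qbar$. There are $\eta_0>0$ and finitely many nontrivial characters of $\mathbb G_m^r$ such that every point of $W(\qbar)$ whose coordinates have height at most $\eta_0$ is in the kernel of one of them.
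\end{thm}

Call a symmetric integer matrix $a=(a_{ij})$ of size $5$ \emph{admissible} if it is nonzero, has zero diagonal, and has zero row sums. For distinct points $z_1,\dots,z_5$, the product
\[R_a=\prod_{i<j}(Z_i\wedge Z_j)^{a_{ij}}\]
is then independent of the lifts and of the coordinate.

\begin{lem}\label{five}
There are an absolute constant $\eta_0>0$ and a finite set $\mathcal E$ of admissible matrices, independent of $K$, with the following property. If every cross-ratio $\chi$ formed from five distinct points of $\PP^1(K)$ satisfies $h(\rho(\chi))\le\eta_0$, then $R_a\in K^+$ for some $a\in\mathcal E$. Moreover, every admissible matrix has an entry $a_{ij}\ne0$ with $i\le3<j$.
\end{lem}

\begin{proof}
Normalize the points to be $\infty,0,1,s,t$, and consider the cross-ratios
\[s,\quad 1-s,\quad t,\quad 1-t,\quad 1-t/s.\]
Their images under $\rho$ are five fixed rational functions of the four quantities $s,t,\bar s,\bar t$. They therefore lie on a fixed hypersurface in $\mathbb G_m^5$. By Theorem \ref{zhang}, one of finitely many nontrivial monomials in the five cross-ratios has $\rho$ equal to $1$, and so lies in $K^+$. Such a monomial is a nonconstant function of $(s,t)$, so it equals $\pm R_a$ for an admissible $a$.

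For the last claim, suppose that $a_{ij}=0$ whenever $i\le3<j$. The fourth row gives $a_{45}=0$, and the first three rows give $a_{12}=a_{13}=a_{23}=0$. Thus $a=0$.
\end{proof}

\subsection{Circles through small points}

\begin{prop}\label{circle}
For every $m\ge1$ there are $n$ and $\delta>0$, depending only on $d$ and $m$, such that the following holds. If $A,A'\subset\PP^1(K)$ are disjoint sets, each of $n$ points with $\hh_f\le\delta H$, then some circle meets $A$ and contains at least $m$ points of $A'$.
\end{prop}

\begin{proof}
Let $r\ge\max\{m,d+3\}$ be a large integer and let $\eta>0$ be small. Both will be chosen in terms of $d$ and $m$.

\textbf{Step 1: Choice of subsets.} We claim that for suitable $n$ and $\delta$ there are subsets $T\subset A$ and $T'\subset A'$ of size $r$ such that all distinct $x,y\in T\cup T'$ satisfy
\begin{equation}\label{good}
x\ne f(y),\qquad\gamma(x,y)\le\eta H,\qquad\gamma(x,f(y))\le\eta H.
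\end{equation}
The set $A\cup A'\cup f(A\cup A')$ has between $2n$ and $4n$ points, all with $\hh_f\le d\delta H$. By Lemma \ref{gamma}(1) and the positivity of $\gamma$, at most $16n^2(2d\delta+C_0/\sqrt n)/\eta$ ordered pairs from this set have $\gamma>\eta H$. Hence \eqref{good} fails for at most
\[2n+16(d+1)n^2(2d\delta+C_0/\sqrt n)/\eta\]
ordered pairs from $A\cup A'$. If $T$ and $T'$ are chosen at random, a given pair lies in $T\cup T'$ with probability at most $r^2/n^2$. For large $n$ and small $\delta$, the expected number of failing pairs is less than $1$. This proves the claim.

\textbf{Step 2: The height of $f$.} If $T\cup T'$ lies on a circle, we are done. Otherwise choose a coordinate over $K$ in which $T\cup T'$ contains $0,1,\infty$ and a point $w\notin K^+$. By Lemma \ref{gamma}(2), $h(w)\le8\eta H+\log2$.

Let $y$ be any other point of $T\cup T'$, and let $z$ be $y$ or $f(y)$. By \eqref{good}, $z$ differs from $0,1,\infty,w$, and $\gamma\le\eta H$ on all pairs of these five points. Both $z$ and $z/w$ are cross-ratios formed from them, and at least one of the two is not in $K^+$. Hence $h(z)\le16\eta H+2\log2$.

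There are at least $2d+1$ choices of $y$. So Lemma \ref{interpolation}(2) gives $H\le C_1(1+\eta H)$, with $C_1$ depending only on $d$. We take
\[\eta\le\min\{1/(2C_1),\ \eta_0/(8C_1)\}.\]
Then $H\le2C_1$. By Lemma \ref{gamma}(2), every cross-ratio formed from $T\cup T'$ now has $h(\rho(\chi))\le4\eta H\le\eta_0$.

\textbf{Step 3: The circle.} Divide $T$ into parts $T_1,T_2,T_3$ and $T'$ into parts $T_4,T_5$, each of size at least $\lfloor r/3\rfloor$. By Lemma \ref{five}, we can color each element of $T_1\times\dots\times T_5$ by some $a\in\mathcal E$ with $R_a\in K^+$. Let $q\ge2$ be $m$ times the largest absolute value of an entry of a matrix in $\mathcal E$, or $2$ if that is larger. If $r$ is large enough, the product Ramsey theorem \cite[\S5.1]{ramsey} provides subsets $V_i\subset T_i$ of size $q$ such that $V_1\times\dots\times V_5$ has a single color $a$.

Choose $i\le3<j$ with $k=a_{ij}\ne0$. Fix the other three points, and regard $R_a$ as a function on $V_i\times V_j$. Fix also distinct $x,x'\in V_i$ and a point $y'\in V_j$. For $y\in V_j$ we have
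\[\frac{R_a(x,y)R_a(x',y')}{R_a(x,y')R_a(x',y)}=\chi(y)^k,\qquad\text{where }\chi(y)=\frac{(X\wedge Y)(X'\wedge Y')}{(X\wedge Y')(X'\wedge Y)}.\]
The left side lies in $K^+$, so $\rho(\chi(y))^k=1$. Thus $\rho(\chi(y))$ takes one and the same value at $m$ points $y\in V_j$. For any two of these points $y_1,y_2$, the quotient $\chi(y_1)/\chi(y_2)$ lies in $K^+$. This quotient is a cross-ratio of $x,x',y_1,y_2$. So all $m$ points lie on one circle through $x$ and $x'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_cm}]
Let $n_1$ be the integer given by Proposition \ref{circle} for $m=3$, and let $n_2$ be the one for $m=n_1$. Let $\delta_0$ be the smaller of the two values of $\delta$. Put $\delta=\delta_0/d$ and $B=2n_2+(d+1)n_1+2d$.

Suppose that more than $B$ points satisfy $\hh_f\le\delta H$, and let $S_0$ be the set of points with $\hh_f\le\delta_0H$. By the proposition, some circle $\mathcal C$ contains a subset $A'$ of $S_0$ of size $n_1$. We claim that fewer than $n_1$ points of $S_0$ lie off $\mathcal C$. Otherwise take $n_1$ of them as $A$. The proposition gives a circle that meets $A$ and contains three points of $\mathcal C$, which is impossible.

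If $\hh_f(x)\le\delta H$, then both $x$ and $f(x)$ are in $S_0$. So at least $2d+1$ points $x\in\mathcal C$ have $f(x)\in\mathcal C$. Choose a coordinate over $K$ in which $\mathcal C=\PP^1(K^+)$. Then $f$ and $\bar f$ agree at $2d+1$ points. Hence $f=\bar f$ and $f\in K^+(z)$, contrary to hypothesis.
\end{proof}

\section{Quadratic polynomials and elliptic curves}\label{examples}
To apply Theorem \ref{main} to a family of maps, we must estimate $m_v$ and decide when two members are intertwined. In this section the constants $C$ are absolute.

\subsection{Quadratic polynomials}

\begin{lem}\label{quad_local}
For $f_c(z)=z^2+c$ we have $m_v(f_c)\le\log^+|c|_v+2e_v$ and $\log^+|1-4c|_v\le Cm_v(f_c)$.
\end{lem}

\begin{proof}
The lift $(X_1^2+cX_2^2,X_2^2)$ has resultant $1$, which gives the first bound. If $c\ne1/4$, the two finite fixed points $\alpha,\alpha'$ satisfy $G_v(\alpha,1)=G_v(\alpha',1)=0$ and $(\alpha-\alpha')^2=1-4c$. Thus $g_v(\alpha,\alpha')=-\frac12\log|1-4c|_v$. Now apply Lemma \ref{lower}(1) with $n=2$.
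\end{proof}

The next lemma belongs to the theory of invariant curves of Medvedev and Scanlon \cite{medvedev-scanlon}; see also Nguyen \cite{nguyen}. We include a direct proof.

\begin{lem}\label{quad_intertwined}
If $c,c'\notin\{0,-2\}$ and $f_c,f_{c'}$ are intertwined, then $c=c'$.
\end{lem}

\begin{proof}
Let $\Phi=(f_c,f_{c'})$. Among periodic non-fibral curves choose $Z_0$ so that $a+b$ is least, where $a$ and $b$ are the degrees of the coordinates $x$ and $y$ on it. Put $Z_k=\Phi^k(Z_0)$, and let $n$ be the period.

The map $\Phi^n$ induces a self-map of degree $2^n$ on the normalization of $Z_k$. The poles of $x$ and $y$ together form a finite totally invariant set for it. So the normalization is $\PP^1$, and this set has at most two points. If it had two, an iterate of $f_c$ would be a finite quotient of a power map. It would then be a power map or a Chebyshev map up to sign and conjugacy \cite{milnor}, forcing $c\in\{0,-2\}$. Hence $Z_k$ has a birational parametrization by polynomials $(A_k(t),B_k(t))$.

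The degree of $Z_k\to Z_{k+1}$ is the order of the stabilizer of $Z_k$ in the group $\{\pm1\}^2$ of sign changes. This stabilizer acts faithfully on the $t$-line by affine maps, so it is cyclic and the degree is at most $2$. The product of $n$ consecutive degrees is $2^n$. So each degree equals $2$, and the coordinates have degrees $a,b$ on every $Z_k$.

If $(1,-1)$ stabilized $Z_k$, then the image of $Z_k$ under $(\mathrm{id},f_{c'})$ would be a periodic curve with degrees $a/2,b$, contradicting minimality. The same argument excludes $(-1,1)$. The stabilizer is therefore generated by $(-1,-1)$, and we may choose $t$ so that $A_k$ and $B_k$ are odd. Then
\begin{equation}\label{semi}
A_k(t)^2+c=A_{k+1}(p_kt^2+q_k)
\end{equation}
for some constants $p_k\ne0$ and $q_k$.

Suppose that $a>1$. By \eqref{semi}, $A_{k+1}-c$ is a linear polynomial times a square. By oddness, so is $A_{k+1}+c$. As $c\ne0$, the two squares account for all $a-1$ critical points of $A_{k+1}$. So for every $k$ the finite critical values of $A_k$ are $\pm c$, and $0$ is not a critical point. Differentiating \eqref{semi} at a critical point of $A_k$ shows that $c^2+c$ is a critical value of $A_{k+1}$. Thus $c^2+c=\pm c$, which is excluded.

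Hence $a=1$, and likewise $b=1$. So $Z_k$ is a line $y=\alpha_kx$, with $\alpha_{k+1}=\alpha_k^2$ and $c'=\alpha_{k+1}c$ for all $k$. It follows that $c'/c$ equals its own square, so $c'=c$.
\end{proof}

\subsection{Elliptic curves}
For an elliptic curve $E$ in Weierstrass form, let $f_E$ be the map of degree $4$ with $f_E(x(P))=x(2P)$. Then $\hh_{f_E}(x(P))$ is twice the N\'eron--Tate height of $P$. Using a model with coefficients that are rational functions of $j=j(E)$, we see that $H(f_E)\le C(1+h(j))$.

\begin{lem}\label{lattes}
We have $\log^+|j|_v\le Cm_v(f_E)$. If $f_E$ and $f_{E'}$ are intertwined, then $E$ and $E'$ are isogenous over $\qbar$.
\end{lem}

\begin{proof}
Over $\C_v$ choose a model $y^2=p(x)$ of discriminant $1$, with $p$ a monic cubic with roots $t_1,t_2,t_3$. Then
\[\prod_ip'(t_i)=-\frac1{16},\qquad j=\Bigl(16\sum_ip'(t_i)\Bigr)^3.\]
We have $f_E=\psi/(4p)$, where $\psi$ is a monic quartic with $\psi(t_i)=p'(t_i)^2$. The corresponding lift $F$ has resultant $\pm1$. It satisfies $F(1,0)=(1,0)$ and $F(t_i,1)=(p'(t_i)^2,0)$, so
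\[g_v(t_i,\infty)=\tfrac12\log|p'(t_i)|_v.\]
By Lemma \ref{lower}(1), each $\log|p'(t_i)|_v$ is at least $-Cm_v(f_E)$. The formula for their product then gives $\log|16p'(t_i)|_v\le Cm_v(f_E)$. The first claim follows.

A periodic non-fibral curve for $(f_E,f_{E'})$ has a preimage in $E\times E'$, and multiplication by $2$ carries one of its components to a periodic curve $W$. This curve dominates both factors, and its normalization has a self-map of degree greater than $1$. It therefore has genus $1$ and is isogenous to both $E$ and $E'$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{bounded_degree}]
Let $(\alpha,f)$ denote $(c,f_c)$ in part (1) and $(j,f_E)$ in part (2). By the preceding estimates, $H(f)$ is bounded above and below by constant multiples of $\max\{1,h(\alpha)\}$.

If $h(\alpha)$ is bounded in terms of $D$ and $\eps$, there are only finitely many possibilities for $\alpha$. The result then follows from Northcott's theorem, applied to points of bounded degree. In part (2) we use here that any twist of a fixed model becomes isomorphic to it over an extension of degree at most $6$. We may thus assume that $h(\alpha)$ is large. In particular $\hns(\alpha)>0$, so $\alpha\notin\Q$.

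Let $L$ be the Galois closure of $K$. Suppose that a place $w$ of $L$ lies over a place of $\Q(\alpha)$ of local degree greater than $1$. Then some element of the decomposition group of $w$ moves $\alpha$. Since $[L:\Q]\le D!$, there is a single automorphism $\sigma$ of $L$ with $\sigma\alpha\ne\alpha$ and
\[\sum_{w\text{ fixed by }\sigma}n_w\log^+|\alpha|_w\ge\frac{\eps h(\alpha)}{D!}.\]
By Lemmas \ref{quad_local} and \ref{lattes}, the left side is at most $C+C\sum n_wm_w(f)$, summed over the same places. As $h(\alpha)$ is large, \eqref{weight} holds over $L$ with a constant depending only on $D$ and $\eps$. By Lemmas \ref{quad_intertwined} and \ref{lattes}, $f$ and $f^\sigma$ are not intertwined. Theorem \ref{main} and the height bound noted after it complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{abelian}]
Any finite set of points of $\qab$ lies in an abelian number field $L$ containing $c$, so it suffices to prove the bound over $L$. Let $\Sigma$ consist of the $s$ given primes and the infinite place of $\Q$. Then $m_w(f_c)=0$ unless $w$ lies over $\Sigma$. So for some $p\in\Sigma$, the places over $p$ contribute at least $H(f_c)/(s+1)$ to $H(f_c)$.

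Since $L$ is abelian, these places share one decomposition group. By hypothesis this group contains an element $\sigma$ with $\sigma c\ne c$. Thus \eqref{weight} holds with $\eps=1/(s+1)$. The maps $f_c$ and $f_{\sigma c}$ are not intertwined, by Lemma \ref{quad_intertwined}. Finally, $\max\{1,h(c)\}\le CH(f_c)$ by Lemma \ref{quad_local}. The result follows from Theorem \ref{main}.
\end{proof}

\end{document}
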